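\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

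\title[A sub-Weyl bound for Shintani's zeta function]{A sub-Weyl bound for Shintani's zeta function over the Eisenstein field, in the $t$ and conductor aspects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the zeta function of binary cubic forms over $\bQ(\sqrt{-3})$, twisted by a Hecke character, by the power $\frac{11}{72}+\epsilon$ of its analytic conductor. The estimate is uniform in the height and in the conductor of the character, which may be prime. The exponent is smaller than Weyl's $\frac16$, and smaller than Bourgain's exponent $\frac{13}{84}$ for the Riemann zeta function.
\end{abstract}

\maketitle

\section{Introduction}

Bounds for a zeta function on its critical line are measured as powers of the analytic conductor. Convexity gives the exponent $\frac14$, the methods of Burgess and Weyl lead to $\frac3{16}$ and $\frac16$, and the Lindel\"of Hypothesis predicts $0$. Hough and Lee \cite{HL21} broke convexity for Shintani's zeta function of binary cubic forms over $\bQ$, with exponent $\frac14-\frac1{396}$ in the $t$ aspect. They suggested that the Lindel\"of Hypothesis holds for this function, although the Riemann Hypothesis does not, and they named the conductor aspect as a further goal. This article treats both aspects at once over the Eisenstein field, and goes beyond the Weyl exponent in each.

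Let $k=\bQ(\sqrt{-3})$, with ring of integers $\cO$ and norm $\N$. Let $V_\cO$ be the space of binary cubic forms over $\cO$, on which $\GL_2(\cO)$ acts by $\gamma\cdot f(x,y)=f((x,y)\gamma)/\det\gamma$. For a Hecke character $\chi$ of $k$ of finite order, the zeta function of Shintani \cite{S72} and Datskovsky--Wright \cite{DW86} is
\begin{equation}
\xi(s,\chi)=\sum_{\substack{f\in\GL_2(\cO)\backslash V_\cO\\ \Disc(f)\ne0}}\frac{1}{|\Stab(f)|}\frac{\chi(\Disc(f))}{\N(\Disc(f))^{s}},\qquad \RE(s)>1.
\end{equation}
It continues to $\bC$, with poles at most at $1$ and $\frac56$. If $\chi$ has conductor $(q)$, put
\[
T=\N q\,(1+|t|)^2 .
\]
The function has degree four over $k$. For the characters considered below its analytic conductor at $\frac12+it$ is $T^4$, so that convexity corresponds to $T^{1+\epsilon}$ and the Weyl bound to $T^{\frac23+\epsilon}$.

\begin{theorem}\label{main}
Suppose that $(q,6)=1$ and that $\chi^6$ has the same conductor as $\chi$. For every $\epsilon>0$ and all real $t$,
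\begin{equation}
\xi\left(\tfrac12+it,\chi\right)\ll_\epsilon T^{\frac{11}{18}+\epsilon}.
\end{equation}
The Lindel\"of Hypothesis for the Hecke $L$-functions of $k$ implies the bound $T^{\frac12+\epsilon}$.
\end{theorem}

The hypothesis admits the trivial character, for which the theorem gives $|t|^{\frac{11}9+\epsilon}$ against the convexity bound $|t|^{2+\epsilon}$. For a prime modulus it admits all but at most six of the characters. By Mellin inversion, when $q\ne1$ a smoothed sum of $\chi(\Disc(f))$ over the classes with $\N(\Disc(f))\le X$ has cancellation once $X>\N q^{\frac{11}9+\epsilon}$, where convexity requires $X>\N q^{2+\epsilon}$. The proof uses the cube roots of unity in $k$ in an essential way, and it gives no new bound over $\bQ$.

\subsection{Discussion of method}
Binary cubic forms are not treated as lattice points here, and there is no differencing. The first step writes their class numbers as products of two residues of Kubota's Dirichlet series of sextic Gauss sums. To prove this we restrict the cubic theta function of a quadratic extension $K/k$ to $\PGL_2$ over $k$. Its Fourier coefficients become sextic Gauss sums, and the square of its constant term counts the cubic algebras with resolvent $K$.

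Each residue has a short approximate functional equation. After Poisson summation in the discriminant one finds, roughly,
\[
\xi\left(\tfrac12+it,\chi\right)\approx\sum_{\N m\le T}\frac{\overline\chi(m)}{\N m^{\frac12-it}}\,L\left(\tfrac12+it,\chi\chi_m\right)L\left(\tfrac12+it,\chi\overline\chi_m\right),
\]
where $\chi_m$ is a sextic residue symbol. This sum has length $T$, whereas the usual approximate functional equation has length $T^2$.

It remains to bound a second moment of Hecke $L$-functions. The sextic large sieve leads exactly to the Weyl exponent. We pass it by bounding the long dual sums with the $L^2$ norm of an incomplete metaplectic Eisenstein series of level $q$, and by amplifying the shorter ones with sixth powers.

\subsection{Background and related work}
Hough and Lee extended their method to Maass form twists in \cite{HL22}. For prime moduli, Pierce and Xu \cite{PX20} bound character sums at general forms slightly beyond the range of Poisson summation. For comparison with Theorem \ref{main}, the exponent $\frac16$ for all Dirichlet $L$-functions is due to Petrow and Young \cite{PY23}, and $\frac{13}{84}$ for $\zeta(s)$ to Bourgain \cite{B17}.

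The metaplectic theory which we use is that of Kubota \cite{K69}, Patterson \cite{P77} and Kazhdan--Patterson \cite{KP84}. The sextic residues are the coefficients of a theta function studied numerically by Br\"oker and Hoffstein \cite{BH16}. Their relation to class numbers, Proposition \ref{identity}, serves here as a tool, and no priority is claimed for it. It is proved in full because we know of no published proof.

The duality between products of two Kubota series and products of two Hecke $L$-functions underlies the work of Diaconu \cite{D04}; see also \cite{FHL03}, \cite{DIPP26}. The large sieve for characters of fixed order was developed by Heath-Brown \cite{HB00} and Blomer, Goldmakher and Louvel \cite{BGL14}, and its expected optimal form was recently obtained by de Faveri \cite{dF26}. Lemma \ref{sieve} is an inequality of that strength and is not claimed as new. We derive the version that we need by Heath-Brown's recursion.

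\section*{Notation}
Put $\lambda=\sqrt{-3}$ and $S=\{\infty,2,\lambda\}$. A superscript $S$ removes the Euler factors at $S$. An element of $\cO$ is \emph{primary} if it is prime to $2$ and $\equiv1\bmod3$. Each ideal prime to $6$ has a unique primary generator. The letters $c,d,p,q$ denote primary elements, $p$ is prime, and $Q=\N p$. A \emph{class function} is a function of $c$ which depends only on the image of $c$ in $k_2^\times\times k_\lambda^\times$ modulo sixth powers, and hence only on $c\bmod72$.

Let $e(x)=\exp(2\pi i\operatorname{Tr}(x/\lambda))$, and let $\psi=\prod\psi_v$ be the character of $\bA_k/k$ with $\psi_\infty=\overline e$. We write $\leg uc$ for the sextic residue symbol. The sextic Hilbert symbol is normalized by $(u,p)_6=\leg up$ for units $u$ of $k_p$, and $(a,b)=(a,b)_6^2$ is the cubic one. For coprime $c,c'$, reciprocity reads $\leg{c}{c'}=r(c,c')\leg{c'}{c}$. Here $r=\pm1$ is symmetric, bimultiplicative and defined modulo $72$, and $r(c,c)=\leg{-1}c$. The value of $\epsilon$ may change from line to line.

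\section{Background}

\subsection{The approximate functional equation}
The sextic Gauss sums
\[
g(n,c)=\sum_{u\bmod c}\leg uc e\left(\frac{nu}c\right)
\]
satisfy, for $a$ and $c'$ prime to $c$,
\begin{equation}\label{gauss}
g(an,c)=\overline{\leg ac}g(n,c),\qquad g(n,cc')=\leg c{c'}\leg{c'}cg(n,c)g(n,c').
\end{equation}
Let $p^j\,\|\,n$ and $i\ge1$. Then $g(n,p^i)$ is $Q^j$ times a Gauss sum for $\leg\cdot p^i$ if $i=j+1$, is $Q^i-Q^{i-1}$ if $i\le j$ and $6\mid i$, and vanishes otherwise. In particular $|g(n,c)|^2\le\N c\,\N\gcd(n,c)$.

For primary $n$ and a class function $\Psi$, define
\[
D(n,s;\Psi)=\sum_c\frac{\Psi(c)g(n,c)}{\N c^{\frac12+s}},\qquad \tau(n;\Psi)=\N n^{\frac1{12}}\Res_{s=\frac23}D(n,s;\Psi).
\]
The following is proved in \cite{KP84} and \cite{EP92}; see also \cite[Sections 1--3]{BH16}.

\begin{theorem}\label{kubota}
The function
\[
\Lambda(n,s;\Psi)=\N n^{\frac s2-\frac14}\frac{\Gamma(6s-3)}{\Gamma(s-\frac12)}\zeta_k^S(6s-2)D(n,s;\Psi)
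\]
is holomorphic apart from possible simple poles at $\frac13$ and $\frac23$, and is bounded at infinity in vertical strips. It satisfies $\Lambda(n,1-s;\Psi)=\sum_jR_j(s)\Lambda(n,s;\Psi_j)$. The sum is finite, $R_j$ and $\Psi_j$ depend only on $\Psi$ and $n\bmod72$, and $R_j$ is holomorphic and bounded in vertical strips in $\RE(s)\ge\frac12$. Moreover $D(np^6,s;\Psi)$ and $D(n,s;\Psi)$ have the same residue at $\frac23$.
\end{theorem}

The last assertion is the periodicity theorem.

\begin{lemma}\label{afe}
Fix a primary class $\nu\bmod 72$ and class functions $\Psi_0,\Psi_1$, and put $\Psi_{(s)}=\Psi_0+(s-\frac23)\Psi_1$. There is a function $G(c,w)$, depending on $c$ only modulo $72$, with the following properties. In $\RE(w)>\frac12$ it decays rapidly in vertical strips, and $G(c,w)-\Psi_0(c)/(w-\frac23)$ is holomorphic. If $n\equiv\nu$ and $D(n,s;\Psi_{(s)})$ is holomorphic at $\frac23$, then for each polynomial with $P(w)=P(1-w)$,
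\begin{equation}\label{afe_eq}
P(\tfrac23)\,\N n^{\frac1{12}}D(n,s;\Psi_{(s)})\Big|_{s=\frac23}=\frac1{2\pi i}\int_{(2)}P(w)\,\N n^{\frac w2-\frac14}\sum_c\frac{G(c,w)g(n,c)}{\N c^{\frac12+w}}\,dw .
\end{equation}
\end{lemma}

\begin{proof}
Integrate $P(w)(w-\frac13)e^{w^2}\Lambda(n,w;\Psi_{(w)})/(w-\frac23)$ around the strip $-1\le\RE(w)\le2$. The only pole is at $\frac23$. On the left edge replace $w$ by $1-w$ and apply the functional equation. Then divide by a constant.
\end{proof}

When $\Psi_0=0$, the left side of \eqref{afe_eq} is $P(\frac23)\tau(n;\Psi_1)$ and $G$ is holomorphic. Theorem \ref{main} will be deduced from this case and two propositions.

\begin{proposition}\label{identity}
There are finitely many classes $\nu_j$ and class functions $\Psi_j,\Psi_j'$ such that, for every $\chi$ of conductor prime to $6$ and $\RE(s)$ large,
\[
\xi(s,\chi)=L^S(2s,\chi^2)\sum_j\beta_j(s,\chi)\sum_{n\equiv\nu_j\bmod72}\frac{\tau(n;\Psi_j)\overline{\tau(n;\Psi_j')}\,\chi(n)}{\N n^s}.
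\]
The $\beta_j$ are holomorphic and uniformly bounded in $\RE(s)\ge\frac12$.
\end{proposition}

Call a character $\omega$ of $(\cO/72q)^\times$ \emph{admissible} if its component modulo $q$ is primitive. For $0\ne m\in\cO$ put $L(s,\omega,m)=\sum_c\omega(c)\leg mc\N c^{-s}$.

\begin{proposition}\label{moment}
For admissible $\omega$ and $1\le M\le T^{1+\epsilon}$,
\[
\sum_{0<\N m\le M}\left|L\left(\tfrac12+it,\omega,m\right)\right|^2\ll M^{\frac12}T^{\frac{11}{18}+\epsilon}.
\]
\end{proposition}

\subsection{Background regarding the cubic cover of $\PGL_2$}
The facts about the cover recalled here are from \cite[Chapters I and II]{KP84}. Let $F$ be a number field containing $k$. The threefold cover of $\GL_2(\bA_F)$ with twisting parameter $-1$ descends to $\PGL_2$. It splits over the rational points, over the unipotent groups $\{\bn(x)\}$ and $\{\overline\bn(x)\}$, and over the standard maximal compact subgroup $\bK_v$ for $v\nmid3$. There is a lift $\bt(y)$ of $\operatorname{diag}(y,1)$, compatible with these splittings, such that, with $\bw$ the Weyl element,
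\begin{equation}\label{relations}
\bt(a)\bt(b)=(a,b)\bt(ab),\quad \bw\bt(y)\bw^{-1}=\bt(y^{-1}),\quad \overline\bn(x^{-1})=\bn(x)\bt(x^2)\bw\bn(x).
\end{equation}

Let $(\rho,\cH_v)$ be the irreducible unitary projective representation of $X_v=F_v^\times/F_v^{\times3}$ with $\rho(a)\rho(b)=(a,b)\rho(ab)$. Its matrix coefficients span all functions on $X_v$. For finite $v\nmid3$, with uniformizer $\pi$, it has an orthonormal basis $e_i=\rho(\pi^i)e_0$, $i\bmod3$, where $e_0$ is fixed by the units. The group $F^\times/F^{\times3}$ is a self-dual lattice in the restricted product of the $X_v$. Hence $\cH=\bigotimes\cH_v$ has an $F^\times$-invariant functional $\delta$, unique up to a scalar, which we normalize by
\begin{equation}\label{delta}
\delta(z)\overline{\delta(z')}=\sum_{x\in F^\times/F^{\times3}}\langle\rho(x)z,z'\rangle .
\end{equation}
It follows that the mean of $\delta(\rho(y)z)\overline{\delta(\rho(y)z')}$ over $y\in F^\times\backslash\bA_F^1$ is $\langle z,z'\rangle$.

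Let $I_v(s)$ be the space of smooth genuine $\cH_v$-valued functions with $f(\bn(x)\bt(y)g)=|y|^s\rho(y)f(g)$. The Eisenstein series $E(s,f)$ is formed from $\delta(f(g))$. At a finite place the intertwining operator $M_v(s):I_v(s)\to I_v(1-s)$ is holomorphic off the line $\RE(s)=\frac12$, and $M_v(s)M_v(1-s)$ is a scalar with a simple zero at $s=\frac23$ \cite[\S I.2]{KP84}. For finite $v\nmid3$ it multiplies the spherical vector by $\zeta_v(6s-3)/\zeta_v(6s-2)$.

The image $\Theta_v\subset I_v(\frac13)$ of $M_v(\frac23)$ is irreducible and has a unique Whittaker model \cite[Theorem II.2.5]{KP84}. The residues of $E$ at $\frac23$ realize $\bigotimes\Theta_v$ on square integrable automorphic forms. We write $\theta_\varphi$ for the form with constant term $\delta(\varphi(g))$. For $v\nmid3$ let $\varphi_0$ be the spherical vector, with $\varphi_0(1)=e_0$. If also $v$ is finite, with residue field of order $Q$, its Whittaker function for an unramified character $\psi'$ is given by \cite[Theorem I.4.2]{KP84}. Writing $W(y)$ for $W(\bt(y))$, it is supported on $v(y)\ge0$, where
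\begin{equation}\label{whittaker}
W(y\pi^3)=\frac{W(y)}Q,\qquad W(y)=\begin{cases}1&v(y)=0,\\ Q^{-1}\sum_{u\in(\cO_v/\pi)^\times}(u,y)\psi'(u/y)&v(y)=1,\\0&v(y)=2.\end{cases}
\end{equation}

We use Zagier's form of the Rankin--Selberg method \cite{Z81}. Let $A$ be an automorphic function and $E(s,f)$ an Eisenstein series, linear or metaplectic, whose product descends to $\PGL_2$. Suppose that $A-A_0$ decays rapidly in the cusp, where $A_0$ is left invariant under $\bn(\bA_F)\bt(F^\times)$ and homogeneous of degree $\frac23$ in $|y|$. With $A_N$ the constant term, and with sections regarded as scalar functions, put
\[
R(s)=\int_{F^\times\backslash\bA_F^\times}\int_{\bK}\big((A_N-A_0)f\big)(\bt(y)g)\,dg\,\frac{d^\times y}{|y|}.
\]
Write $[\cdot,\cdot]$ for the integral of a product over $F^\times\backslash\bA_F^1\times\bK$. On unfolding, the integral of $A$ against $E$ truncated at a large height $Y$ equals
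\begin{equation}\label{zagier}
R(s)+[A_0,f]\frac{Y^{s-\frac13}}{s-\frac13}-[A_0,M(s)f]\frac{Y^{\frac23-s}}{s-\frac23}-\int_{|y|>Y}(A_N-A_0)(f+M(s)f).
\end{equation}
Thus if $E$ is holomorphic at $\frac23$, then $R$ has at most a simple pole there, with residue $[A_0,M(\frac23)f]$. In the linear case $\Res_{s=1}R=\Res_{s=1}E\cdot\int A$.

\subsection{Class numbers of binary cubic forms}
This subsection proves Proposition \ref{identity}. The symbols $X_v,\cH_v,\delta$ now refer to $k$. Fix a class $\nu\bmod72$ and $\eta\in\{\pm1,\pm2,\pm\lambda,\pm2\lambda\}$. A \emph{constant} is a nonzero number which depends only on $\eta$ and $\nu$.

We first write Kubota's series in terms of $\delta$. For nonzero $m\in\cO_p$ and $y\in p\cO_p$, let
\begin{gather*}
\varepsilon_p(y)=|y|^{-\frac12}\int_{\cO_p}\overline{\psi_p(x^2/y)}\,dx,\qquad G_p(m,y)=\varepsilon_p(y)|y|^{-\frac12}\int_{\cO_p^\times}(u,y)_6\,\psi_p(mu/y)\,du,\\
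Y_p(m,s)=e_0+\sum_{i\ge1}G_p(m,p^i)Q^{-is}e_i .
\end{gather*}
The vector $G_p(m,y)\rho(y)e_0$ depends on $y$ only through $|y|$. For a unit $u$, the evaluation of the Gauss sums gives
\begin{equation}\label{Yrel}
Y_p(mu^2,s)=\rho(u)Y_p(m,s),\qquad Y_p(mp^6,s)=(1-Q^{2-6s})e_0+Q^{3-6s}Y_p(m,s).
\end{equation}
For $z\in\cH_S=\bigotimes_{v\in S}\cH_v$, expanding the product and using the invariance of $\delta$ under $c$ gives
\begin{equation}\label{adelic}
\delta\Big(z\otimes\bigotimes_pY_p(\eta n,s)\Big)=D(n,s;\Psi_z),\qquad \Psi_z(c)=\delta\big(\rho(c)^{-1}z\otimes e_0\big)\overline{\leg\eta c}\prod_{p\mid c}\varepsilon_p(c).
\end{equation}
By reciprocity for residue symbols and for quadratic Gauss sums, $\Psi_z$ is a class function. If $\Psi_z=0$ then $\delta$ kills every idelic translate of $z\otimes e_0$, since $k$ has class number one. In that case $z=0$ by irreducibility.

For $n\equiv\nu$ let $K=k[\sqrt{\eta n}]$. Put $h=1$ if $K$ is a field and $h=3$ if $K=k\times k$. In the second case the objects attached to $K$ are tensor products over the two factors. Write $\eta n=r_v\sigma_v^2$ in $k_v$, as follows. At $\infty$ take $r_v=1$. At $2$ and $\lambda$ take $r_v=\eta\nu$, with $\sigma_v$ the cube of a unit. At $p$ take $\sigma_p=p^{i_p}$, with $r_p$ of valuation $0$ or $1$. Then $K_v=k_v[\sqrt{r_v}]$, which is independent of $n$ for $v\in S$. If $n_0$ is the product of the primes dividing $n$ to an odd power, then $|\sigma|^2$ and the absolute discriminant $|D_K|$ are constant multiples of $\N n_0$.

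The cover over $K$ restricts to the square, that is, the conjugate, of the cover over $k$. The group $K_v^\times/K_v^{\times3}$ is the orthogonal sum of $X_v$ and the kernel $X_v^-$ of the norm. Therefore
\[
\cH_{K,v}=\overline{\cH_v}\otimes\cH_v^-,\qquad\delta_K=\overline\delta\otimes\delta^-,
\]
and $\delta^-$ satisfies \eqref{delta} with the sum taken over the kernel $X^-(K)$ of the norm on $K^\times/K^{\times3}$. For $v\ne\lambda$ the group $X_v^-$ is trivial unless $v$ is finite and split. In that case $x\mapsto(x,x^{-1})$ identifies it with $X_v$. We denote the basis vectors of $\cH_v^-$ by $e_i^-$.

The Whittaker coefficient of $\theta_\varphi$ over $K$, for the character $x+y\sqrt{\eta n}\mapsto\psi(y)$, has the form
\[
\kappa\prod_vW_{\varphi_v}\big(\bt(\sigma_v^{-1})g_v\big).
\]
Here the local models belong to $x+y\sqrt{r_v}\mapsto\psi_v(y)$. They are normalized by \eqref{whittaker} outside $S$, and are fixed independently of $n$ at $S$.

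\begin{lemma}\label{kappa}
$|\kappa|^2$ is a constant multiple of $h\,\N n_0^{\frac12}$.
\end{lemma}

\begin{proof}
Let $F$ be a simple factor of $K$, with its factor $\kappa_F$ of $\kappa$. Take $\varphi$ fixed and nonzero above $S$, and spherical elsewhere. In this proof $\sim$ denotes equality up to a product of fixed nonzero local factors at the places above $S$. Put $\varrho=|D_F|^{-\frac12}\Res_{s=1}\zeta_F^S(s)/\zeta_F^S(2)$.

The spherical linear Eisenstein series has residue $\sim\varrho/2$ at $1$. The scalar part of the metaplectic intertwining operator has residue $\sim\varrho/6$ at $\frac23$. The Maass--Selberg relation therefore gives $\|\theta_\varphi\|^2\sim6\varrho^{-1}\vol(F^\times\backslash\bA_F^1)$. For $A=|\theta_\varphi|^2$, formula \eqref{whittaker} shows that the unramified part of $R(s)$ is $\zeta_F^S(s)\zeta_F^S(3s-1)/\zeta_F^S(2s)$. The translation by $\sigma$ contributes $|\sigma|_F^{s-1}$. Comparing residues at $s=1$,
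\[
|\kappa_F|^2\sim3\vol(F^\times\backslash\bA_F^1)\big/\Res_{s=1}\zeta^S_F(s)\sim3|D_F|^{\frac12}.
\]
Now multiply over the one or two factors $F$.
\end{proof}

For $\varphi\in\Theta_{K,v}$, $f\in I_v(s)$ and $f'\in I_v(\frac13)$, define integrals over the group over $k_v$,
\[
Z_v(s)=\int_{k_v^\times}\int_{\bK_v}(W_\varphi f)(\bt(y)g)\,dg\,\frac{d^\times y}{|y|}\in\cH_v,\qquad b_v=\int_{\bK_v}\varphi(g)\cdot f'(g)\,dg\in\cH_v^- ,
\]
where the dot contracts $\overline{\cH_v}$ with $\cH_v$. Since $W_\varphi(\bt(y)g)\ll|y|^{\frac23}$, the first is holomorphic in $\RE(s)>\frac13$. For $v\ne\lambda$ we always take $f$ and $f'$ spherical. Put $Z_p^*(s)=(1-Q^{1-3s})Z_p(s)$. Below, $\vartheta$ denotes a number of modulus one, not always the same.

\begin{lemma}\label{local}
\emph{(i)} For $\varphi=\varphi_0$ we have $Z_p^*(s)=Y_p(r_p,s)$ and $b_p=e_0^-$.

\emph{(ii)} If $K_p$ is split and $\varphi=\varphi_1:=(Q+1)\,\bt(p)\varphi_0\otimes\bt(p^{-1})\varphi_0$, then
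\[
Z_p^*(\tfrac23)=\vartheta Q^{\frac16}(1+Q^{-1})e_{-1},\qquad b_p=e_1^-+e_{-1}^- .
\]
The formulas for $b_v$ also hold at $v=2$, and the first holds at $\infty$.
\end{lemma}

\begin{proof}
(i) The value of $b_v$ is immediate, and $Z_p(s)=\sum_iW_\varphi(p^i)Q^{i(1-s)}e_i$. By \eqref{whittaker}, $W_\varphi(p^{i+3})=Q^{-2}W_\varphi(p^i)$ for $i\ge0$, so $Z_p^*$ is the sum over $0\le i\le2$.

Suppose that $r=r_p$ is a unit. The term $i=2$ vanishes. Write $\varpi=\leg\cdot p$, and let $\mathfrak g$ and $J$ denote Gauss and Jacobi sums modulo $p$. In both the split and the inert case,
\[
Q^2W_\varphi(p)=\sum_{x,y\bmod p}\varpi^2(x^2-ry^2)\psi_p(y/p)=\overline\varpi(r)J(\varpi^3,\varpi^2)\mathfrak g(\overline\varpi^2)=\overline\varpi(r)\overline{\mathfrak g(\varpi^3)}\mathfrak g(\varpi).
\]
This is $QG_p(r,p)$, as required. If $r$ has valuation one, use it as the uniformizer. The term $i=1$ vanishes, and since $r^2=\sqrt r\cdot(\sqrt r)^3$ we have $Q^2W_\varphi(r^2)=\sum_u(u,r)\psi_p(u/r)=G_p(r,r^2)$.

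(ii) Put $\varphi^\pm=\bt(p^{\pm1})\varphi_0$. The vector $\varphi^+\otimes\varphi^-$ is fixed by the elements of $\bK_p$ which are diagonal modulo $p$. The cosets of this subgroup are represented by $\bn(a)$, $\bn(a)\bw$ and $\bn(a)\overline\bn(x^{-1})$, with $a,x\bmod p$ and $x\ne0$. By \eqref{relations}, the $\bK_p$-average of $\varphi_1$ is
\[
\frac1Q\sum_a\bn(a)\Big(\varphi^+\otimes\varphi^-+\varphi^-\otimes\varphi^++\sum_{x\ne0}(x,p)\,\varphi^+\otimes\bn(x)\varphi^+\Big).
\]
Evaluating at the identity gives $b_p$, because $\sum_x(x,p)=0$. Let $W$ be the function \eqref{whittaker}. It is the same for both factors, since $-1$ is a cube. At $\bt(p^i)$, the first two terms have total Whittaker function $2W(p^{i+1})W(p^{i-1})$. This is $2Q^{-2l-1}W(p)$ for $i=3l+2\ge2$, and zero otherwise. The third term contributes $QW(p)$ for $i=-1$, and zero otherwise. Summing, $Z_p^*(s)=W(p)Q^s(1+Q^{1-3s})e_{-1}$, and $|W(p)|=Q^{-\frac12}$.
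\end{proof}

Let $a_S=a_\lambda\otimes a_2$, where $a_\lambda\in\cH_\lambda^-$ is arbitrary and $a_2$ is $e_0^-$ or, if $K_2$ is split, $e_1^-+e_{-1}^-$.

\begin{lemma}\label{value}
There is a holomorphic $\cH_S$-valued function $z(s)$ near $\frac23$, depending only on $\eta,\nu,a_S$, with the following property. Let $n\equiv\nu$ and let each $\varphi_p$ be $\varphi_0$ or $\varphi_1$, almost all being $\varphi_0$. Then the series on the left below is holomorphic at $\frac23$, and
\begin{equation}\label{value_eq}
\N n_0^{\frac1{12}}\,\delta\Big(z(s)\otimes\bigotimes_p\rho(\sigma_p)Z_p^*(s)\Big)\Big|_{s=\frac23}=\vartheta\, h^{-\frac12}\,\delta^-\Big(a_S\otimes\bigotimes_pb_p\Big),
\end{equation}
with $\vartheta$ depending only on $\eta$ and $n$. Moreover $z(\frac23)=0$.
\end{lemma}

\begin{proof}
The map $\varphi\mapsto\varphi(1)$ from $\Theta_{K,\lambda}$ to $\cH_{K,\lambda}$ is nonzero and equivariant for the torus, hence onto. Taking $f'$ supported close to the Borel subgroup, we can thus arrange $b_\lambda=a_\lambda$. Extend $f'$ to a section of $I_\lambda(1-s)$ whose restriction to $\bK_\lambda$ is independent of $s$, and put $f_\lambda=M_\lambda(1-s)f'$. Choose $\varphi_2$ and $\varphi_\infty$ by Lemma \ref{local}. The simple zero of $M_\lambda(s)M_\lambda(1-s)$ cancels the pole of $\zeta_k^S(6s-3)$. So $M(s)f$ and $E(s,f)$ are holomorphic at $\frac23$.

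Apply \eqref{zagier} over $k$ to the restriction $A$ of $\theta_\varphi$. Its constant term over $K$ serves as $A_0$, since $|y|_K^{1/3}=|y|^{2/3}$. By the remark after \eqref{delta}, $[A_0,M(\frac23)f]$ is a constant multiple of $\delta^-(\bigotimes b_v)$. The Fourier modes over $K$ which survive in $A_N-A_0$ are those indexed by $k^\times$. Unfolding them and translating by $\sigma$ gives
\[
R(s)=\kappa|\sigma|^{s-1}\zeta_k^S(3s-1)\,\delta\Big(\bigotimes_{v\in S}Z_v(s)\otimes\bigotimes_p\rho(\sigma_p)Z_p^*(s)\Big).
\]
By Lemma \ref{kappa}, $|\kappa||\sigma|^{-\frac13}$ is a constant multiple of $h^{\frac12}\N n_0^{\frac1{12}}$. Comparing residues proves \eqref{value_eq}, with $z(s)$ a constant multiple of $\bigotimes_{v\in S}Z_v(s)$.

We prove $z(\frac23)=0$ by averaging over squarefree $n$, with every $\varphi_p=\varphi_0$. Let $\Psi_0,\Psi_1$ be the class functions attached by \eqref{adelic} to $z(\frac23)$ and $z'(\frac23)$, and let $\ell(n)$ be the left side of \eqref{value_eq}. By \eqref{delta}, $|\ell(n)|^2$ is bounded by a fixed multiple of the number of $x\in X^-(K)$ which are unramified outside $S$. These give cubic algebras with discriminant of norm $O(\N n)$, as recalled in \eqref{mass} below. Hence $\sum_{\N n\le X}|\ell(n)|\ll X^{1+\epsilon}$.

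On the other hand, Lemma \ref{afe} gives
\[
\ell(n)=\sum_{c\text{ cubefree}}\frac{g(n,c)}{\N c}U_c\Big(\frac{\N c}{\N n^{1/2}}\Big),
\]
where $U_c$ is smooth, decays rapidly, and satisfies $U_c(x)=\Psi_0(c)x^{-\frac16}+O(x^{-\epsilon})$ for $x\le1$. Fix a prime $c_0$. Multiply by $\overline{g(n,c_0)}$ and sum over squarefree $n\equiv\nu$ with a smooth nonnegative weight on $\N n\asymp X$. The term $c=c_0$ gives $(C\Psi_0(c_0)+o(1))X^{\frac{13}{12}}$ with $C>0$.

In the other terms we may assume $\N c\le X^{\frac12+\epsilon}$. Insert $\mu^2(n)=\sum_{d^2\mid n}\mu(d)$. The sum over $c$ is trivially $O(X^{\frac14+\epsilon})$, so the $d$ with $\N d>X^{\frac15}$ contribute $O(X^{\frac{21}{20}+\epsilon})$. For smaller $d$, the function $n'\mapsto g(d^2n',c)\overline{g(d^2n',c_0)}$ has period $cc_0$ and mean zero; it vanishes identically if $d$ is not prime to $cc_0$. The sum over $n'$ has length $\gg X^{\frac35}$, so it is negligible by Poisson summation. Since $\frac{21}{20}<\frac{13}{12}$, we get $\Psi_0(c_0)=0$. Every class contains a prime, so $\Psi_0=0$ and $z(\frac23)=0$.
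\end{proof}

\begin{proof}[Proof of Proposition \ref{identity}]
Put $\Psi=\Psi_{z'(2/3)}$. We claim that for every $n\equiv\nu$,
\begin{equation}\label{tau}
\tau(n;\Psi)=\vartheta\,h^{-\frac12}\,\delta^-\Big(a_S\otimes\bigotimes_pa_p\Big),
\end{equation}
where $\vartheta$ is independent of $a_S$ and, for $p^j\,\|\,n$,
\[
a_p=Q^{\frac12\lfloor j/6\rfloor}\times\begin{cases}e_0^-&j\equiv0,1,3,4\bmod6,\\ e_1^-+e_{-1}^-&j\equiv2\bmod6\text{ and $K_p$ split},\\0&\text{otherwise.}\end{cases}
\]

Let $y_i(s)=\rho(p^{-i})Y_p(r_pp^{2i},s)$. In the series in \eqref{value_eq}, replace $z(s)$ by a fixed vector and, at the primes $p\mid n$, replace $Z_p^*$ by one of the $y_i$. By \eqref{Yrel}, \eqref{adelic} and the invariance of $\delta$, the result is a Kubota series whose index is $n_0$ times a square. The choice $z'(\frac23)$, $i=i_p$ gives $D(n,s;\Psi)$. By \eqref{Yrel},
\[
y_{i+3}(s)-Q^{3-6s}y_i(s)=(1-Q^{2-6s})e_{-i}.
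\]
So the $y_i$ span $\cH_p$ near $\frac23$, and the series has at most a simple pole there for arbitrary vectors at the primes $p\mid n$. As $z(\frac23)=0$, the value in \eqref{value_eq} is the residue for the vectors $z'(\frac23)$ and $Z_p^*(\frac23)$.

By periodicity, the residue is unchanged when $y_i=y_i(\frac23)$ is replaced by $y_{i+3}$. Write $\equiv$ for congruence modulo the differences $y_{i+3}-y_i$. The last display gives $y_i\equiv(1+Q^{-1})e_{-i}$ for all $i\ge0$. We compare this with the explicit values of the $y_i$.
\begin{itemize}
\item If $r_p$ is a unit, then $y_0=e_0+\vartheta Q^{-\frac23}e_1$, so $e_{-2}\equiv\vartheta Q^{-\frac13}e_0$. If $K_p$ is inert, then also $y_1=(1-Q^{-1})e_{-1}$, so $e_{-1}\equiv0$.
\item If $r_p$ has valuation one, then $y_0=e_0+\vartheta Q^{-\frac56}e_2$ and $y_2=(1-Q^{-2})e_{-2}$. So $e_{-1}\equiv\vartheta Q^{-\frac16}e_0$ and $e_{-2}\equiv0$.
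\end{itemize}
Thus, in the three cases defining $a_p$, the vector $Q^{i_p/6}y_{i_p}$ is congruent to $\vartheta Q^{\frac12\lfloor j/6\rfloor}Z_p^*(\frac23)$ with $\varphi_p=\varphi_0$, to the same expression with $\varphi_p=\varphi_1$, and to $0$. Since $\N n^{\frac1{12}}=\N n_0^{\frac1{12}}\prod Q^{i_p/6}$, Lemmas \ref{local} and \ref{value} prove \eqref{tau}.

We compare \eqref{tau} with the orbit count. Classes of binary cubic forms correspond to cubic $\cO$-algebras. By \cite[Theorem 6.1]{DW86}, $\xi(s,\chi)=\sum_E|\Aut E|^{-1}\prod_{v<\infty}\xi_v(E_v)$, summed over the \'etale cubic algebras $E/k$. Here, with $u=\chi(v)\N v^{-s}$ and $\zeta_{E_v}$ written as a function of $\N v^{-s}$,
\[
\xi_v(E_v)=\frac{u^{v(\Disc E)}}{(1-u^4)(1-\N v\,u^6)}\frac{\zeta_{E_v}(u^2)}{\zeta_{E_v}(u^4)}.
\]
By Kummer theory, the algebras with quadratic resolvent $K$ are parametrized by $x\in X^-(K)$ up to inversion, compatibly with localization. For any function $\Phi$ of such algebras,
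\begin{equation}\label{mass}
\sum_E\frac{\Phi(E)}{|\Aut E|}=\frac1{2h}\sum_{x\in X^-(K)}\Phi(E_x).
\end{equation}
If $K_p$ is inert or ramified, then $(1-u^2)(1-Qu^6)\xi_p$ equals $1+u^4$ or $u+u^3$. If $K_p$ is split, it equals $1+2u^2+u^4$, $1-u^2+u^4$ or $u^2$, according as $x_p$ is trivial, a nontrivial unit class, or not a unit class. In these three cases $\langle\rho(x_p)a,a\rangle$ is $1,1,0$ for $a=e_0^-$, and $2,-1,1$ for $a=e_1^-+e_{-1}^-$. Hence in every case
\[
(1-u^2)\xi_p=\sum_{j\equiv v_p(r_p)\bmod2}\langle\rho(x_p)a_p,a_p\rangle u^j .
\]
The same computation shows that $\xi_2$, as a function of $x_2$, is a combination of the functions $\langle\rho(x_2)a_2,a_2\rangle$. The function $\xi_\lambda$ is a combination of the functions $\langle\rho(x_\lambda)a_\lambda,a_\lambda'\rangle$, with $a_\lambda,a_\lambda'$ in a fixed basis. The coefficients are holomorphic and bounded in $\RE(s)\ge\frac12$.

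Each $K$ arises from exactly one pair $(\eta,n_0)$, and a choice of the exponents $j$ is a choice of $n$. The sum over $x$ is evaluated by \eqref{delta} and \eqref{tau}, in which $\vartheta$ cancels against its conjugate. Summing over $\eta$ and $\nu$ proves the proposition.
\end{proof}

\subsection{Bounds for exponential sums}
Residue symbols and Gauss sums are linked by
\begin{equation}\label{H}
g(n,c_1)\overline{g(n,c_2)}=\sum_{m\bmod c_1c_2}H(m;c_1,c_2)\,e\Big(\frac{nm}{c_1c_2}\Big).
\end{equation}
Here $H(m;c_1,c_2)$ is the sum of $\leg{u_1}{c_1}\overline{\leg{u_2}{c_2}}$ over $u_i\bmod c_i$ with $u_1c_2-u_2c_1\equiv m\bmod c_1c_2$. It vanishes unless $\gcd(c_1,c_2)\mid m$, and $|H|\le\N\gcd(c_1,c_2)$. For $c_1c_2$ prime to $c_1'c_2'$, the Chinese Remainder Theorem gives
\begin{equation}\label{Hmult}
H(m;c_1c_1',c_2c_2')=r(c_1,c_2')\,r(c_1',c_2)\,H(m;c_1,c_2)H(m;c_1',c_2').
\end{equation}
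For a finitely supported sequence $b$ put $\mathcal S(n;b)=\sum_cb(c)g(n,c)/\N c$.

\begin{lemma}\label{poisson}
Let $M,C\ge1$, and let $a(c)$ be supported on $\N c\asymp C$, in one class modulo $72$. Put $a_{d,y}(c)=a(dc)(\N(dc)/C)^{\epsilon+iy}$ and $N_d=(MC)^\epsilon C^2/(M\N d^2)$. Then
\begin{align*}
\sum_{0<\N m\le M}\Big|\sum_ca(c)\leg mc\Big|^2&\ll M\sum_d\Big(\sum_c|a(dc^6)|\Big)^2\\
&\quad+(MC)^\epsilon M\sum_d\int_{-\infty}^{\infty}\sum_{0<\N n\le N_d}|\mathcal S(n;a_{d,y})|^2e^{-|y|}\,dy .
\end{align*}
\end{lemma}

\begin{proof}
For $c_1\equiv c_2\bmod72$ consider the kernel $\mathcal K_m(c_1,c_2)=\sum_{d\mid c_1,c_2}H(m;c_1/d,c_2/d)$. For such pairs $r(c_1,c_2)=\leg{-1}{c_2}$. So \eqref{Hmult} gives $H(m;c_1,c_2)=\prod_ph_p(v_p(c_1),v_p(c_2))$, where $h_p(i,j)=\leg{-1}p^{ij+j}H(m;p^i,p^j)$.

Let $m=p^vm'$ with $p\nmid m'$, put $\theta=\leg{m'}p$, and let $\phi$ be Euler's function. Directly from the definition, $h_p(i,i)=\phi(p^i)$ for $i<v$ or $i=0$, and $h_p(i,i)=0$ for $i>v$. If $v\ge1$, then $h_p(v,v)$ is $(Q-2)Q^{v-1}$ or $-Q^{v-1}$, according as $6\mid v$ or not. For $i\ne j$, the value is $\phi(p^v)\theta^{i-j}$ if $\min(i,j)=v$ and $6\mid v$, and is zero otherwise. The local factor of $\mathcal K_m$ is therefore
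\[
\sum_{l\le\min(i,j)}h_p(i-l,j-l)=Q^i\,\mathbf 1_{i=j<v}+\phi(p^v)\,\theta^{i-j}\,\mathbf 1_{6\mid v}\,\mathbf 1_{i,j\ge v}.
\]
This matrix is positive semidefinite and dominates $\leg m{p^i}\overline{\leg m{p^j}}$. Hence $\mathcal K_m$ dominates $\leg m{c_1}\overline{\leg m{c_2}}$. The kernel $\mathcal K_0$ is diagonal and positive.

With $\varkappa=2\pi/\sqrt3$, the left side in the lemma is thus
\[
\ll\sum_d\sum_{c_1,c_2}a(dc_1)\overline{a(dc_2)}\sum_{m\in\cO}e^{-\varkappa\N m/M}H(m;c_1,c_2).
\]
By Poisson summation and \eqref{H}, the inner sum equals
\[
\frac M{\N(c_1c_2)}\sum_{n\in\cO}e^{-\varkappa M\N n/\N(c_1c_2)}g(n,c_1)\overline{g(n,c_2)} .
\]
Since $g(0,c)=0$ unless $c$ is a sixth power, $n=0$ gives the first term. The terms with $\N n>N_d$ are negligible. In the others write $e^{-x}=\frac1{2\pi i}\int_{(\epsilon)}\Gamma(z)x^{-z}dz$ and apply Cauchy's inequality.
\end{proof}

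\begin{lemma}\label{sieve}
If $N\ge1$ and $b$ is supported on $\N c\asymp B$, then, with $\alpha=\frac76$,
\begin{equation}\label{sieve_eq}
\sum_{0<\N n\le N}|\mathcal S(n;b)|^2\ll(NB)^\epsilon\big(N^\alpha+N^{\frac16}B\big)\frac{\|b\|_2^2}B .
\end{equation}
\end{lemma}

\begin{proof}
We suppress $\epsilon$-th powers of the parameters. Let $\Delta(M,B)$ be the squared operator norm of the matrix $\leg mc$, where $m,c$ are primary and free of sixth powers, $\N m\le M$ and $\N c\le B$. By reciprocity and duality, $\Delta(M,B)\ll\Delta(B,M)$. Suppose that for some $\frac76<\alpha\le2$,
\begin{equation}\label{hyp}
\Delta(M,B)\ll M^\alpha+M^{\frac16}B .
\end{equation}
This holds for $\alpha=2$ by the classical large sieve \cite{H68}, as the characters $\leg\cdot m$ are distinct and primitive modulo the radical of $m$. Every nonzero element of $\cO$ is the product of an $S$-unit, a sixth power and such an $m$. Summing over the first two factors shows that \eqref{hyp} persists when the rows run over all nonzero elements of norm at most $M$.

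We deduce \eqref{sieve_eq} with the same $\alpha$. Write $c=c_0c'$, where $c_0\mid n^\infty$ and $c'$ is prime to $n$. For each $n$ there are $O((NB)^\epsilon)$ choices of $c_0$. By Cauchy's inequality we may fix $c_0$ and $d=\gcd(n,c_0)$, and sum over them afterwards. Now $|g(n,c_0)|^2\le\N c_0\N d$, while $g(n,c')=\overline{\leg n{c'}}g(1,c')$ vanishes unless $c'$ is squarefree. The symbol itself enforces the coprimality of $n$ and $c'$. By \eqref{gauss} and \eqref{hyp}, the pair $(c_0,d)$ contributes
\[
\ll\frac{\N d}B\Big(\Big(\frac N{\N d}\Big)^\alpha+N^{\frac16}\frac B{\N c_0}\Big)\sum_{c'}|b(c_0c')|^2 .
\]
Summing with the divisor bound gives \eqref{sieve_eq}.

Insert \eqref{sieve_eq} in Lemma \ref{poisson}, after splitting into dyadic ranges and classes. This gives
\[
\Delta(M,B)\ll M+M^{\frac56}B^{\frac13}+M^{1-\alpha}B^{2\alpha-1}.
\]
The last term is at most the second when $M\ge B^\beta$, where $\beta=\frac{12\alpha-8}{6\alpha-1}<2$. Since $\Delta$ increases with $M$, we obtain $\Delta(M,B)\ll M+M^{\frac56}B^{\frac13}+B^{\alpha'}$ for all $M$, with $\alpha'=\frac13+\frac{5\beta}6=\frac{12\alpha-7}{6\alpha-1}$. Interchange $M$ and $B$, and note that $B^{\frac56}M^{\frac13}\le M^{\frac16}B+M^{\frac76}$. This proves \eqref{hyp} for $\alpha'$. The iterates of $\alpha\mapsto\alpha'$ starting from $2$ decrease to $\frac76$.
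\end{proof}

The next estimate uses the shape of the coefficients, and is what carries us past the Weyl exponent. Let $\omega$ be admissible, let $V$ be smooth and supported in $[\frac14,4]$, and let
\begin{equation}\label{special}
b(c)=\mathbf 1_{c\equiv\nu\bmod72}\ \omega(c)\,\N c^{-it}\,V(\N c/B).
\end{equation}

\begin{lemma}\label{eisenstein}
For $b$ as in \eqref{special} and $N\ge T$,
\[
\sum_{\N n\le N}|\mathcal S(n;b)|^2\ll\|V\|_{C^{10}}^2\Big(N+\frac{B^2}T\Big).
\]
\end{lemma}

\begin{proof}
Assume $\|V\|_{C^{10}}=1$. Put $y=N^{-\frac12}$, $R=By$ and $t_1=1+|t|$. Let $\mathcal V$ be the set of primitive row vectors $v=(c,u)\in\cO^2$ with $c\equiv\nu\bmod72$, and put $[v]=\leg uc$. For $\gamma$ in the principal congruence subgroup $\Gamma(72)\subset\SL_2(\cO)$ we have Kubota's relation
\begin{equation}\label{symbol}
[v\gamma]=[v]\,\overline{\leg{\gamma_{21}}{\gamma_{11}}}.
\end{equation}
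Indeed, if $v\gamma=(c',u')$, then $\gamma_{11}u'\equiv u\bmod c'$, $c'\equiv\gamma_{11}c\bmod72u$ and $c'\equiv\gamma_{21}u\bmod\gamma_{11}$. Reciprocity gives \eqref{symbol} when $u\ne0$ is prime to $\gamma_{11}$. The general case reduces to this one on replacing $(v,\gamma)$ by $(v\bn(x),\bn(-x)\gamma)$ for a suitable $x\in72\cO$.

Consider functions $\Phi(z)=|z_1|^{-2it}\Phi_0(z/\sqrt R)$ on $\bC^2$, where $\Phi_0$ has bounded derivatives and is supported in a fixed compact subset of $\{z_1\ne0\}$. On $G=\SL_2(\bC)$ put
\[
E_\Phi(g)=\sum_{v\in\mathcal V}[v]\,\omega(c)\,\Phi(vg).
\]
This transforms by a unitary character under $\Gamma=\{\gamma\in\Gamma(72):q\mid\gamma_{21}\}$. We claim that
\begin{equation}\label{norm}
\int_{\Gamma\backslash G}|E_\Phi|^2\ll\N q\,R^2\Big(1+\frac{R^2}T\Big).
\end{equation}

The vectors with $c$ prime to $q$ form $O(1)$ orbits under $\Gamma$. Let $v$ represent one of them. Its stabilizer in $G$ consists of the maps $v'\mapsto v'+x\det(v',v)v$ with $x\in\bC$, and such a map lies in $\Gamma$ exactly when $x\in72q\cO$. Unfold this orbit in one factor $E_\Phi$. We obtain an integral of $\Phi(z)$ over $z=vg\in\bC^2$, against the integral of $\overline{E_\Phi}$ over $x\in\bC/72q\cO$. The support of $\Phi$ has volume $O(R^2)$. In the inner integral, sort the terms $v'=(c',u')$ by $m=\det(v',v)$. Only $\N m\ll R^2$ can occur, and $m=0$ contributes $O(\N q)$.

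For $m\ne0$ write $v'=v_m+jv$ with $j\in\cO$. The contribution of $m$ is conjugate to
\[
\frac1{\N m}\sum_{\substack{j\bmod72qm\\ v'\in\mathcal V}}[v']\,\omega(c')\int_\bC\Phi(v_mg+xz)\,dx .
\]
The shift $j\mapsto j+72ml$, for $l\in\cO$, is induced by an element of $\Gamma(72)$ fixing $v$. By \eqref{symbol} it preserves $[v']$. It changes $c'$ by $72mlc$, so the sum vanishes unless $q\mid m$, by primitivity. The phase $t\log|z_1|$ has no stationary point on the line of integration, so two integrations by parts bound the integral by $O(t_1^{-2})$. There are $O(R^2/\N q)$ nonzero multiples $m$ of $q$, each contributing $O(\N q\,t_1^{-2})$. This proves \eqref{norm}.

Next let $g_x=\bn(x)\operatorname{diag}(\sqrt y,1/\sqrt y)$, with $x$ in a fundamental parallelogram for $\cO$. Apply Sobolev's inequality near $(a,a')=(1,0)\in\bC^2$ to the function
\[
|a|^{2it}E_\Phi\big(g_x\operatorname{diag}(a,a^{-1})\,\overline\bn(a'/t_1)\big).
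\]
Its derivatives of order at most three are combinations, with bounded coefficients, of $O(1)$ functions of the same kind. The matrices which occur fill a set $\Omega$ on which Haar measure is $\asymp y^{-2}t_1^{-2}\,dx\,da\,da'$. If $g$ and $\gamma g$ both lie in $\Omega$, then comparing bottom rows gives $\N\gamma_{21}\ll N/t_1^2$ and $|\gamma_{21}x+\gamma_{22}|\ll1$. The bottom row determines $\gamma$ up to $O(1)$ choices. As $q\mid\gamma_{21}$, the map $\Omega\to\Gamma\backslash G$ has multiplicity $O(N/T)$. By \eqref{norm},
\begin{equation}\label{horocycle}
\int_{\bC/\cO}|E_\Phi(g_x)|^2dx\ll y^2t_1^2\cdot\frac NT\cdot\N q\,R^2\Big(1+\frac{R^2}T\Big)=R^2\Big(1+\frac{R^2}T\Big).
\end{equation}

Finally take $\Phi_0(z)=|z_1|^{-2}V(|z_1|^2)U(z_2/z_1)$, where $U\in C_c^\infty(\bC)$ and $|\widehat U|\ge1$ on the unit disc. Poisson summation in $u$ gives
\[
E_\Phi(g_x)=y^{2-it}B\sum_{n\in\cO}\mathcal S(n;b)\,\widehat U(ny)\,e(nx).
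\]
The lemma follows from \eqref{horocycle} and Parseval's identity.
\end{proof}

\begin{lemma}\label{amplify}
Let $b$ be as in \eqref{special}, with $\|V\|_{C^{10}}\le T^\epsilon$. If $1\le N\le T^{1+\epsilon}$ and $B\le(NT)^{\frac12+\epsilon}$, then
\[
\sum_{0<\N n\le N}|\mathcal S(n;b)|^2\ll N^{\frac12}T^{\frac{11}{18}+\epsilon}.
\]
\end{lemma}

\begin{proof}
Lemma \ref{sieve} gives the bound $N^{\frac23}T^{\frac12+\epsilon}$, which suffices for $N\le T^{\frac23}$. Lemma \ref{eisenstein} gives $T^{1+\epsilon}$, which suffices for $N\ge T^{\frac79}$.

In the remaining range put $P=(T/N)^{\frac16}\ge T^{\frac1{27}}$, and let $p\nmid n$ with $P<\N p\le2P$. The terms with $p\nmid c$ in $\mathcal S(n;b)$ and $\mathcal S(np^6;b)$ agree. The other terms have $p\,\|\,c$ in the first sum, and $p^6\,\|\,c$ or $p^7\,\|\,c$ in the second. By \eqref{gauss},
\[
|\mathcal S(n;b)|\le|\mathcal S(np^6;b)|+P^{-\frac12}|\mathcal S(n;b_1)|+|\mathcal S(n;b_6)|+|\mathcal S(n;b_7)|.
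\]
Here $b_i\ll T^\epsilon$ is supported on $\N c\asymp B/P^i$, and depends on $p$ but not on $n$.

Square, sum over $n$ and average over $p$. Each $n$ is prime to $\gg P^{1-\epsilon}$ of the primes. Each element of norm $O(T)$ has $O(1)$ representations as $np^6$. Use Lemma \ref{eisenstein} for the first term and Lemma \ref{sieve} for the others. The total is
\[
\ll T^\epsilon\Big(\frac TP+\frac{N^{\frac16}B}{P^2}+N^{\frac76}\Big)\ll T^\epsilon\big(T^{\frac56}N^{\frac16}+NT^{\frac16}\big).
\]
Both terms in the last bracket are at most $N^{\frac12}T^{\frac{11}{18}}$ when $T^{\frac23}\le N\le T^{\frac79}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Proposition \ref{moment}]
Apart from Euler factors at $6qm$, the function $L(s,\omega,m)$ is a primitive Hecke $L$-function, with analytic conductor $O(MT)$ at $\frac12+it$. Apply its approximate functional equation \cite[Theorem 5.3]{IK04}. Split off the part of each ideal which divides $(6qm)^\infty$, at a cost of $T^\epsilon$. Insert a smooth dyadic partition, split into classes modulo $72$, and separate the conductor by Mellin inversion. Any polar term is $O(T^\epsilon)$. It then suffices to bound
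\[
\frac1C\sum_{0<\N m\le M}\Big|\sum_ca(c)\leg mc\Big|^2,
\]
where $a$ has the form \eqref{special} with length $C\le(MT)^{\frac12+\epsilon}$ and $\|V\|_{C^{10}}\le T^\epsilon$.

Apply Lemma \ref{poisson}. The first term contributes $O(MT^\epsilon)$. In the second we may assume $|y|\le T^\epsilon$. Then $a_{d,y}$ is a bounded multiple of a sequence \eqref{special} of length $B=C/\N d$. Each dyadic range of $B$ contains $O(C/B)$ values of $d$. We may assume $N_d\ge1$, and up to factors $T^\epsilon$ we have $N_d=B^2/M\le T$ and $B\le(N_dT)^{\frac12}$. By Lemma \ref{amplify} the range contributes
\[
\ll\frac MB\Big(\frac{B^2}M\Big)^{\frac12}T^{\frac{11}{18}+\epsilon}=M^{\frac12}T^{\frac{11}{18}+\epsilon}.\qedhere
\]
\end{proof}

We turn to the theorem. If $q=1$ we may assume $|t|\ge1$. Then in all cases $L^S(1+2it,\chi^2)\ll T^\epsilon$. By Proposition \ref{identity} it is enough to continue and to bound
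\[
Z(s)=\sum_{n\equiv\nu\bmod72}\tau(n;\Psi)\overline{\tau(n;\Psi')}\,\chi(n)\,\N n^{-s}.
\]

Start with $\RE(s)=10$. Apply Lemma \ref{afe}, with $\Psi_0=0$, to both factors, using variables $w_1,w_2$. Put
\[
u=s+\frac{1-w_1-w_2}2,\qquad z=\frac{w_1-w_2}2,\qquad P=\prod_{\pm,\pm}\Big(s-1\pm\frac{2w_1-1}4\pm\frac{2w_2-1}4\Big).
\]
The polynomial $P$ is invariant under each map $w_i\mapsto1-w_i$. It is divisible by $u-1$ and by $s\pm z-1$. At $w_1=w_2=\frac23$ it takes the value $P_0=(s-\frac76)(s-1)^2(s-\frac56)$. Hence
\begin{equation}\label{double}
Z(s)=\frac1{(2\pi i)^2}\sum_{c_1,c_2}\int_{(2)}\int_{(2)}\frac P{P_0}\,\frac{G_1(c_1,w_1)G_2(c_2,w_2)}{\N c_1^{\frac12+w_1}\N c_2^{\frac12+w_2}}\sum_{n\equiv\nu}\frac{\chi(n)g(n,c_1)\overline{g(n,c_2)}}{\N n^u}\,dw_1dw_2,
\end{equation}
where $G_1,G_2$ are holomorphic and rapidly decreasing in $\RE(w_i)>\frac12$.

For a periodic function $\Phi(n)=\sum_{x\in k/\cO}\widehat\Phi(x)e(nx)$, the series $\sum_{n\ne0}\Phi(n)\N n^{-u}$ is holomorphic except for a possible simple pole at $u=1$. By Poisson summation, in $\RE(u)<0$ it equals
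\begin{equation}\label{lerch}
\gamma(u)\sum_{x\in k^\times}\widehat\Phi(x)\,\N x^{u-1},\qquad\gamma(u)=\Big(\frac{2\pi}{\sqrt3}\Big)^{2u-1}\frac{\Gamma(1-u)}{\Gamma(u)}.
\end{equation}
In each term of \eqref{double}, move both contours to $\RE(w_i)=12$ and apply \eqref{lerch}. The factor $P$ removes the pole.

To find the Fourier coefficients write $c_i=q_ic_i'$, with $q_i\mid q^\infty$ and $c_i'$ prime to $q$. Since $n$ is prime to $q$, only squarefree $q_i$ occur, and there are $O(T^\epsilon)$ of these. By \eqref{gauss} they have three effects. They contribute factors of modulus at most one. They twist the $c_i'$ by characters modulo $72q$ of order dividing $6$. Finally, they replace $\chi(n)$ by $\chi'(n)=\chi(n)\overline{\leg n{q_1}}\leg n{q_2}$. By the hypothesis on $\chi^6$, the character $\chi'$ is primitive modulo $q$, and so is each of its twists by a character modulo $q$ of order dividing $6$.

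The remaining function $\mathbf 1_{n\equiv\nu}\,\chi'(n)g(n,c_1')\overline{g(n,c_2')}$ has frequencies $x=m/(72qc_1'c_2')$, with $m\in\cO$. By \eqref{H} and the Chinese Remainder Theorem, its coefficient at $x$ is
\[
\N q^{-\frac12}\,\chi'(c_1'c_2')\,\overline{\leg{72q}{c_1'}}\leg{72q}{c_2'}H(m;c_1',c_2'),
\]
times a factor of modulus at most one which depends on $c_1',c_2'$ only modulo $72$. After \eqref{lerch}, the powers of $\N c_1'$ and $\N c_2'$ are $-s-z$ and $-s+z$, and all the sums converge absolutely.

Fix $m$ and write $c_i'=a_ib_i$, with $a_i\mid m^\infty$ and $b_i$ prime to $m$. Then $H(m;b_1,b_2)$ vanishes unless $b_1$ and $b_2$ are coprime. In that case, by \eqref{Hmult},
\[
H(m;c_1',c_2')=\pm H(m;a_1,a_2)\leg m{b_1}\overline{\leg m{b_2}},
\]
with a sign determined by the $a_i$ and $b_i$ modulo $72$. For $\RE(s\pm z)\ge\frac12$ the sum over $a_1,a_2$ converges absolutely and is $O(\N m^\epsilon)$, by the bounds for $H$. Expand the periodic functions of $b_1,b_2$ in characters modulo $72$, and remove the coprimality by M\"obius inversion. This expresses $Z(s)$ as a sum of $O(T^\epsilon)$ terms
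\begin{equation}\label{final}
\sum_{m\ne0}\iint\frac P{P_0}\,\beta_m\,\gamma(u)\,\N q^{\frac12-u}\,\N m^{u-1}\,\frac{L(s+z,\omega_1,m)\,\overline{L(\overline s-\overline z,\overline\omega_2,m)}}{L(2s,\omega_1\omega_2,1)}\,dw_1dw_2 .
\end{equation}
Here $\omega_1,\omega_2$ are admissible. The function $\beta_m(s,w_1,w_2)$ is holomorphic for $\RE(w_i)>\frac12$ and $\RE(s\pm z)\ge\frac12$. In vertical strips it is $O(\N m^\epsilon(1+|w_1|+|w_2|)^{-A})$ for every $A$.

The factor $P$ cancels the possible poles at $s\pm z=1$. With $\RE(w_i)=12$, the convexity bound makes \eqref{final} absolutely convergent for $\frac12\le\RE(s)\le10$, away from the zeros of $P_0$. This gives the continuation of $Z(s)$.

Now put $s=\frac12+it$. We have $P/P_0\ll(1+|w_1|+|w_2|)^4$, and $L(1+2it,\omega_1\omega_2,1)^{-1}\ll T^\epsilon$ by the classical zero-free region and Siegel's theorem. By Stirling's formula, on the lines $\RE(w_1)=\RE(w_2)=\sigma>\frac12$,
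\[
\gamma(u)\,\N q^{\frac12-u}\,\N m^{u-1}\ll\N m^{-\frac12}\Big(\frac T{\N m}\Big)^{\sigma-\frac12}(1+|w_1|+|w_2|)^{2\sigma-1}.
\]
Move the two contours together, so that $z$ stays imaginary. For $\N m>T^{1+\epsilon}$ take $\sigma$ large, which makes these terms negligible. For the other $m$ take $\sigma=\frac12+\epsilon$, and truncate at $|\IM(w_i)|\le T^\epsilon$. By Cauchy's inequality,
\[
Z\left(\tfrac12+it\right)\ll1+T^\epsilon\max_{\omega\text{ admissible}}\ \max_{|t'|\le|t|+T^\epsilon}\ \sum_{0<\N m\le T^{1+\epsilon}}\frac{|L(\frac12+it',\omega,m)|^2}{\N m^{\frac12}},
\]
and only $t'$ with $\big||t'|-|t|\big|\le T^\epsilon$ are needed. For these, $\N q(1+|t'|)^2$ is within a factor $T^{O(\epsilon)}$ of $T$. Proposition \ref{moment}, summed over dyadic ranges of $m$, therefore gives $Z(\frac12+it)\ll T^{\frac{11}{18}+\epsilon}$. Under the Lindel\"of Hypothesis the same sum is $O(T^{\frac12+\epsilon})$. This proves Theorem \ref{main}. \qed

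\end{document}
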